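# Weak pinning generates a mass for the membrane model in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an arbitrarily weak pinning potential gives the membrane model on $\mathbb Z^2$ and $\mathbb Z^3$ bounded variance and exponentially decaying covariances. This answers a question of Bolthausen, Cipriani and Kurt and of Schweiger. We also find the order of the variance, the contact density, the free energy and the logarithmic height tails as the pinning strength tends to zero. The proof covers uniformly convex interactions, both δ-pinning and square-well pinning, and interactions of any order $p$ with $3d>2p$. When $3d<2p$, weak pinning does not localize the field.

## 1. Introduction

### The problem and previous results

The membrane model is the random interface with energy $\frac12\sum_x(\Delta\varphi_x)^2$. Pinning of strength $\varepsilon$ replaces each $d\varphi_x$ by $d\varphi_x+\varepsilon\delta_0(d\varphi_x)$. The question is whether every $\varepsilon>0$ makes the variance bounded and the covariance exponentially small, uniformly in the volume.

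For gradient interfaces the answer is yes; see [DV, IV, BV] and the references there. For the membrane model, the best previous results are the following.

* For $d=1$, the critical pinning strength is positive (Caravenna–Deuschel [CD]).
* For $d\ge2$, the free energy and the contact density are positive for every $\varepsilon>0$ (Sakagawa [Sa1, Sa2]).
* Covariances decay stretched-exponentially for $d\ge4$ and exponentially for $d\ge5$ (Bolthausen–Cipriani–Kurt [BCK1, BCK2]).
* For $d\ge4$, Schweiger [Sch] constructed the thermodynamic limit and proved exponential decay. His rate is $c\varepsilon^{1/4}$ for $d\ge5$ and $c\varepsilon^{1/4}|\log\varepsilon|^{-3/8}$ for $d=4$.

This leaves $d=3$ and the physical dimension $d=2$. The authors of [BCK2] write that exponential decay may well hold there, "but we do not know of a method which could successfully be applied". Schweiger [Sch, §1.1] records both the variance and the mass as open in these dimensions.

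We settle both questions. For all small $\varepsilon$, uniformly in the volume,
$$
|\operatorname{Cov}(\varphi_x,\varphi_y)|\le
\begin{cases}
C\varepsilon^{-2}\,e^{-c\varepsilon|x-y|},&d=2,\\
C\varepsilon^{-2/5}\,e^{-c\varepsilon^{2/5}|x-y|},&d=3.
\end{cases}
$$

### The model

Write $|x|$ for the sup norm on $\mathbb Z^d$, $\nabla_iu(x)=u(x+e_i)-u(x)$, and $\nabla^ju$ for the tensor of all $j$-fold differences. The norm of $\ell^2(S)$ is $\|\cdot\|_S$, and we omit $S$ when $S=\mathbb Z^d$.

Fix integers $d,p\ge1$. Let
$$Du(x)=\sum_{|z|\le r}M_z\nabla^pu(x+z),$$
where the $M_z$ are linear maps into a Euclidean space. Assume that $\|Du\|\ge c\|\nabla^pu\|$ for all finitely supported $u$. The **membrane model** is the case $p=2$, $D=\Delta$; here $\|\Delta u\|=\|\nabla^2u\|$ by Plancherel's theorem. Gradient models have $p=1$.

Let $V$ be even and $C^2$, with $V(0)=0$ and $c_-\le V''\le c_+$ as quadratic forms, where $c_->0$. Fix $a\ge0$. Let $\nu$ be the uniform probability measure on $[-a,a]$, with $\nu=\delta_0$ if $a=0$. For finite $\Lambda\subset\mathbb Z^d$, extend $\varphi\in\mathbb R^\Lambda$ by zero and put
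$$
H(\varphi)=\sum_{x\in\mathbb Z^d}V(D\varphi(x)),\qquad
\mu(d\varphi)=\frac{e^{-H(\varphi)}}{Z_\Lambda^\varepsilon}\prod_{x\in\Lambda}\big(d\varphi_x+\varepsilon\nu(d\varphi_x)\big).
$$
For $a>0$ this is a square well of depth $\beta$, where $\varepsilon=2a(e^\beta-1)$. The field is centred by symmetry.

Expanding the product gives $\mu=\sum_{A\subset\Lambda}\mathbf P(A)\mu_A$, where
$$
\mu_A(d\varphi)=\frac{e^{-H(\varphi)}}{Z_A}\prod_{x\in A}\nu(d\varphi_x)\prod_{x\in\Lambda\setminus A}d\varphi_x,
\qquad \mathbf P(A)=\frac{\varepsilon^{|A|}Z_A}{Z^\varepsilon_\Lambda}.
$$
We call $A$ the *pinned set*, write $\mathbf E$ for expectation under $\mathbf P$, and set $\bar A=A\cup\Lambda^c$.

### Scales

For $s\ge1$ define
$$
\sigma(s)^2=\begin{cases}s^{2p-d},&d<2p,\\ \log(es),&d=2p,\\ 1,&d>2p,\end{cases}
\qquad g(s)=\frac{s^d}{\sigma(s)}.
$$
If $3d>2p$, then for $s,t\ge1$,
$$
1\le\sigma(s)\le\sigma(ts)\le t^p\sigma(s),\qquad g(ts)\ge t^{1/2}g(s).\tag{1}
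$$
Fix an arbitrary $\varepsilon_0>0$. For $0<\varepsilon\le\varepsilon_0$ define $\lambda\ge1$, $h$, $\xi$ and $N$ by
$$
\varepsilon g(\lambda)=\varepsilon_0,\qquad h=\sigma(\lambda),\qquad \xi^{2p}=\lambda^dh^2,\qquad N=\lambda(1+\log_2h).
$$
Then $\varepsilon/h=\varepsilon_0\lambda^{-d}$ and $\xi\ge\lambda$.

For $t\ge h$, let $s_t\ge\lambda$ solve $(s_t/\lambda)^d=t^2/\sigma(s_t)^2$, and call the common value $I(t)$. If $d<2p$, then $\xi=\lambda$ and $I(t)=(t/h)^{d/p}$.

For the membrane model, the orders as $\varepsilon\to0$ are:

| | variance $h^2$ | density $\lambda^{-d}$ | decay rate $1/\xi$ |
|---|---|---|---|
| $d=2$ | $\varepsilon^{-2}$ | $\varepsilon^2$ | $\varepsilon$ |
| $d=3$ | $\varepsilon^{-2/5}$ | $\varepsilon^{6/5}$ | $\varepsilon^{2/5}$ |
| $d=4$ | $\log\frac1\varepsilon$ | $\varepsilon(\log\frac1\varepsilon)^{-1/2}$ | $\varepsilon^{1/4}(\log\frac1\varepsilon)^{-3/8}$ |
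| $d\ge5$ | $1$ | $\varepsilon$ | $\varepsilon^{1/4}$ |

Positive constants $c,C$, including those implicit in $\asymp$, depend only on $d,p,D,c_\pm,a,\varepsilon_0$.

### Results

**Theorem 1.** Assume $3d>2p$; for the membrane model this means $d\ge2$. The following hold for all $0<\varepsilon\le\varepsilon_0$, all finite $\Lambda$ and all $x,y\in\Lambda$.

**(a) Exponential decay.** $|\mu(\varphi_x\varphi_y)|\le Ch^2e^{-c|x-y|/\xi}$.

**(b) Tails and variance.** For $t\ge h$,
$$e^{-CI(t)}\le\mu(\varphi_x\ge t)\le Ce^{-cI(t)},$$
where the lower bound assumes $\operatorname{dist}(x,\Lambda^c)>N+s_t$. In particular, $\mu(\varphi_x^2)\asymp h^2$ if $\operatorname{dist}(x,\Lambda^c)>N+\lambda$.

**(c) Correlations persist up to distance $\xi$.** If $d<2p$ and $\operatorname{dist}(x,\Lambda^c)>N+\lambda$, then
$$\operatorname{Var}_\mu\Big(\sum_{|z-x|<\xi}\varphi_z\Big)\ge ch^2\xi^{2d}.$$

**(d) Density and free energy.** We have $c\lambda^{-d}\le\mathbf P(x\in A)\le C\lambda^{-d}$, where the upper bound assumes $\operatorname{dist}(x,\Lambda^c)>N$. Along cubes $\Lambda\uparrow\mathbb Z^d$, the lower and upper limits of $|\Lambda|^{-1}\log(Z_\Lambda^\varepsilon/Z^0_\Lambda)$ are both $\asymp\lambda^{-d}$.

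**Theorem 2.** If $3d<2p$ and $\varepsilon$ is small enough, then for every fixed $t$ we have $\mu(|\varphi_x|\le t)\to0$ as $\operatorname{dist}(x,\Lambda^c)\to\infty$.

**Theorem 3.** Take $D=\Delta$, $V(t)=t^2/2$, $a=0$ and $d\ge2$, where $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$. For every $\varepsilon>0$, the measures $\mu$ converge as $\Lambda\uparrow\mathbb Z^d$ to a translation-invariant measure. Its covariance $\Gamma(x)=\operatorname{Cov}(\varphi_0,\varphi_x)$ satisfies, as $\varepsilon\to0$,
$$
\frac{\sum_x|x|^2|\Gamma(x)|}{\sum_x|\Gamma(x)|}\asymp\xi^2\quad(d=2,3),
\qquad
\Gamma(0)\sim\frac{|\log\varepsilon|}{32\pi^2}\quad(d=4).
$$

The main new result is the case $d=2,3$. For $d\ge4$, Theorem 1 extends Schweiger's rates to non-Gaussian interactions and to square wells. It also replaces his prefactor, which is at least $\varepsilon^{-1/2}$, by the optimal $h^2$. The last formula of Theorem 3 closes the factor-two gap between his variance bounds in $d=4$.

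For $d<2p$, part (c) shows that (a) fails as $\varepsilon\to0$ if $\xi$ is replaced by any $o(\xi)$. We do not prove a pointwise lower bound on the covariance as $|x-y|\to\infty$; it is expected to oscillate in sign. We also do not treat the case $3d=2p$.

### Method

We start from the key idea of Deuschel and Velenik [DV]: an empty cell is unlikely because the number of places to insert a pin outweighs the cost of the insertion. They insert pins one by one along a connected chain of cells, so that each pin controls the variance at the next.

For the two-dimensional membrane this step fails, because a nearby pin does not control the slope. We instead run the insertion argument on the tree of $b$-adic cubes. If the parent of a cube is well pinned, insertion is cheap. If not, the parent is one more unlikely cube. A maximum principle combines the two cases (Proposition 8).

Exponential decay then follows from a Combes–Thomas conjugation [CT] of the Helffer–Sjöstrand operator. Poincaré inequalities generated by the pins, together with percolation estimates, were used for this model in [BCK2, Sch]. The two scales $\lambda$ and $\xi$ appear in [Sch] for $d\ge4$.

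## 2. Deterministic estimates

Sections 2 and 3 hold for all $d$ and $p$.

Fix an integer $b\ge r+2p$, large enough for (2) below. A *cube* of side $s=b^j$ is a set $Q=si+\{0,\dots,s-1\}^d$ with $i\in\mathbb Z^d$. It has a parent of side $bs$ and, if $s\ge b$, it has $b^d$ children. Let $Q^*$ be the union of $Q$ and its $3^d-1$ neighbours of the same side.

Suppose that $Y\subset Q$ meets every child of $Q$. Then every polynomial $P$ of degree less than $p$ satisfies
$$
\max_{Q^*}|\nabla^jP|\le Cs^{-j}\max_Y|P|,\qquad 0\le j\le p.\tag{2}
$$
To see this, let $m$ be the supremum of $|P|$ on the real cube $si+[0,s]^d$. By scaling and equivalence of norms, $P$ is $(C_0m/s)$-Lipschitz there, with $C_0=C_0(d,p)$, and the left side of (2) is at most $Cs^{-j}m$. Since $m\le\max_Y|P|+C_0m/b$, it suffices to take $b\ge2C_0$.

We also use the discrete Leibniz rule, obtained by iterating
$$\nabla_i(Fu)(x)=F(x+e_i)\nabla_iu(x)+u(x)\nabla_iF(x).$$
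It bounds $|\nabla^p(Fu)(x)|$ by a sum of terms $|\nabla^ju(x)|$, each multiplied by a $(p-j)$-th difference of $F$ involving only sites of $x+[0,p]^d$.

**Lemma 4.** For every $u:\mathbb Z^d\to\mathbb R$ and every cube $Q$ of side $s\ge b$, there is a polynomial $P$ of degree less than $p$ such that
$$
\|\nabla^j(u-P)\|_{Q^*}\le Cs^{p-j}\|\nabla^pu\|_{Q^*}\quad(0\le j\le p),\tag{3}
$$
$$
\max_Q|u-P|\le C\sigma(s)\|\nabla^pu\|_{Q^*}.\tag{4}
$$

*Proof.* Choose $P$ so that every difference of $u-P$ of order less than $p$ has mean zero on $Q^*$. This is a triangular system for the coefficients of $P$. Iterating the Poincaré inequality on $Q^*$ gives (3).

Let $F$ equal $1$ on $Q$, vanish at distance more than $s/2$ from $Q$, and satisfy $|\nabla^jF|\le Cs^{-j}$ for $j\le p$. Put $v=F(u-P)$. The Leibniz rule and (3) give
$$\|\nabla^pv\|^2+s^{-2p}\|v\|^2\le C\|\nabla^pu\|_{Q^*}^2.$$
By Fourier inversion and Cauchy–Schwarz,
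$$
\max|v|^2\le C\big(\|\nabla^pv\|^2+s^{-2p}\|v\|^2\big)\int_{[-\pi,\pi]^d}\frac{dk}{|k|^{2p}+s^{-2p}}.
$$
The integral is at most $C\sigma(s)^2$. ∎

For $u\in\mathbb R^\Lambda$ define
$$
\mathcal E_A(u)=\|\nabla^pu\|^2+\|u\|_A^2,\qquad
\mathcal E_{A,Q}(u)=\|\nabla^pu\|^2_{Q^*}+\|u\|^2_{A\cap Q},
$$
and put $G_A(x)=\sup_{u\ne0}u(x)^2/\mathcal E_A(u)$.

Call a cube **good** if each of its children meets $\bar A$, and **bad** otherwise.

**Lemma 5.** If $Q$ is a good cube of side $s\ge b$, then $\max_Qu^2\le C\sigma(s)^2\mathcal E_{A,Q}(u)$ for all $u\in\mathbb R^\Lambda$. In particular, $G_A(x)\le C\sigma(s)^2$ for $x\in Q\cap\Lambda$.

*Proof.* Take $P$ from Lemma 4. On $Y=\bar A\cap Q$ we have $u^2\le\mathcal E_{A,Q}(u)$, so (4) gives $P^2\le C\sigma(s)^2\mathcal E_{A,Q}(u)$ there. By (2), this bound extends to $Q$. Now apply (4) again. ∎

## 3. The field given the pinned set

For $x\in\Lambda\setminus A$, let $f_{A,x}$ be the density of $\varphi_x$ under $\mu_A$. It is even, and it is log-concave by Prékopa's theorem. Hence it is nonincreasing on $[0,\infty)$. From the definitions,
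$$
\mathbf P(A\cup\{x\})=\varepsilon\,q_A(x)\,\mathbf P(A),\qquad q_A(x)=\int f_{A,x}\,d\nu.\tag{5}
$$
For $\psi:\mathbb Z^d\to\mathbb R$ put $R_\psi u=e^{\psi}D(e^{-\psi}u)-Du$.

**Lemma 6.** There is a constant $\kappa_0>0$ such that the following hold for all $A\subset\Lambda$ and $x,y\in\Lambda$.

(i) If $\|R_{\pm\psi}u\|^2\le\kappa_0^2\mathcal E_A(u)$ for all $u\in\mathbb R^\Lambda$, then
$$|\mu_A(\varphi_x\varphi_y)|\le Ce^{\psi(x)-\psi(y)}\sqrt{G_A(x)G_A(y)}.$$

(ii) For $t\ge0$, $\mu_A(\varphi_x\ge t)\le e^{-ct^2/G_A(x)}$.

(iii) If $x\notin A$, then $q_A(x)\ge c/\big(1+\sqrt{G_A(x)}\big)$.

*Proof.* **Step 1: the representation.** If $a=0$, put $\Lambda'=\Lambda\setminus A$ and $U=H$. The claims are then trivial when $x$ or $y$ lies in $A$.

If $a>0$, put $\Lambda'=\Lambda$ and
$$U=H+\sum_{z\in A}W_n(\varphi_z),\qquad W_n(t)=W\big(\sqrt n(|t|-a)\big).$$
Here $W$ is the $C^2$ function that vanishes on $(-\infty,0]$ and has $W''(t)=\min(t,1)$ for $t\ge0$.

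Let $m$ be the probability measure proportional to $e^{-U}$ on $\mathbb R^{\Lambda'}$. For $a=0$ it equals $\mu_A$. For $a>0$, its moments and exponential moments converge to those of $\mu_A$ as $n\to\infty$, by dominated convergence. It therefore suffices to prove bounds for $m$ that are uniform in $n\ge1$. In Steps 1–3 we also allow an arbitrary linear function to be added to $U$.

For vector fields $v,w\in H^1(m;\mathbb R^{\Lambda'})$ put
$$
\mathcal B(v,w)=m\Big(\sum_{z,z'}\partial_{z'}v_z\,\partial_{z'}w_z+\langle v,U''w\rangle\Big),
\qquad\partial_z=\frac{\partial}{\partial\varphi_z}.
$$
The Hessian $U''$ is bounded and uniformly positive. By Lax–Milgram there is a unique $v$ with $\mathcal B(v,w)=m(w_x)$ for all $w$. The Helffer–Sjöstrand formula [HS, NS] states that
$$\operatorname{Cov}_m(\varphi_x,\varphi_y)=m(v_y).$$

**Step 2: coercivity.** We claim that every vector field $u$ satisfies
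$$
\mathcal B(u,u)\ge c\,m(\mathcal E_A(u)).\tag{6}
$$
We have $\langle u,H''u\rangle\ge c\|\nabla^pu\|^2$, which proves (6) when $a=0$. When $a>0$, it remains to show that for $z\in A$,
$$
m(u_z^2)\le C\,m\big((\partial_zu_z)^2+W_n''(\varphi_z)u_z^2\big).\tag{7}
$$

Condition on all coordinates except $t=\varphi_z$, and let $J=\{|t|\le a+2n^{-1/2}\}$. We have $0\le\partial_z^2H\le C$, and $0\le W_n\le2$ on $J$. Thus, on $J$, the function $U$ differs from an affine function $\alpha t+\alpha'$ by at most $C$.

If $F$ vanishes at the endpoints of $J$ and $\tilde F=Fe^{-\alpha t/2}$, then
$$
\int_JF'^2e^{-\alpha t}=\int_J\Big(\tilde F'^2+\frac{\alpha^2}4\tilde F^2\Big)\ge\frac{\pi^2}{|J|^2}\int_JF^2e^{-\alpha t}.
$$
Hence $\int_JF^2e^{-U}\le C\int_JF'^2e^{-U}$, uniformly in $\alpha$.

Apply this to $F=\chi u_z$, where $\chi$ equals $1$ for $|t|\le a+n^{-1/2}$, vanishes outside $J$, and is linear in between. Wherever $\chi\ne1$ we have $W_n''=n\ge\max(1,\chi'^2)$. This proves (7).

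**Step 3: conjugation.** Put $u_z=e^{\psi(z)}v_z$. Compare $\mathcal B(e^{-\psi}u,e^\psi u)$ with $\mathcal B(u,u)$. Only the term containing $H''$ changes, and it becomes
$$
m\Big(\sum_z\big\langle (Du+R_\psi u)(z),\,V''(D\varphi(z))\,(Du+R_{-\psi}u)(z)\big\rangle\Big).
$$
The change is at most $C(\kappa_0+\kappa_0^2)\,m(\mathcal E_A(u))$. For small $\kappa_0$, (6) therefore gives
$$
c\,m(\mathcal E_A(u))\le\mathcal B(v,e^\psi u)=e^{\psi(x)}m(u_x)\le e^{\psi(x)}\sqrt{G_A(x)\,m(\mathcal E_A(u))}.
$$
Also $|m(v_y)|\le e^{-\psi(y)}\sqrt{G_A(y)\,m(\mathcal E_A(u))}$. Together these prove (i).

**Step 4: parts (ii) and (iii).** With $\psi=0$, Step 3 bounds the variance of $\varphi_x$ by $CG_A(x)$ under every linear tilt of $m$. Integrating twice gives $\log\mu_A(e^{\tau\varphi_x})\le C\tau^2G_A(x)$, and (ii) follows from Chernoff's bound.

Finally, let $T=a+\sqrt{2\mu_A(\varphi_x^2)}$. The monotonicity of $f_{A,x}$ and Chebyshev's inequality give
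$$q_A(x)\ge\frac{\mu_A(|\varphi_x|\le T)}{2T}\ge\frac1{4T}.$$
This proves (iii). ∎

The next lemma gives bounds in the opposite direction, by the standard entropy argument.

**Lemma 7.** Suppose $\operatorname{dist}(x,\bar A)\ge s\ge1$. Then, for $t\ge0$,
$$
\mu_A(\varphi_x\ge t)\ge\tfrac14e^{-Ct^2/\sigma(s)^2},\qquad q_A(x)\le f_{A,x}(0)\le \frac{C_1}{\sigma(s)}.
$$
If $d<2p$, then also $\mu_A\big(\sum_{|z-x|<s}\varphi_z\ge c\sigma(s)s^d\big)\ge c$.

*Proof.* Let $u$ vanish on $\bar A$, and let $\mu'$ be the law of $\varphi+u$ under $\mu_A$. Its relative entropy with respect to $\mu_A$ is
$$\mathcal H=\mu_A\big(H(\varphi+u)-H(\varphi)\big)\le C\|\nabla^pu\|^2,$$
because the first-order Taylor term is odd in $\varphi$.

Every event $E$ satisfies the entropy inequality $\mu'(E)\log(1/\mu_A(E))\le\mathcal H+\log2$. For a linear functional $X$, symmetry gives $\mu'(X(\varphi)\ge X(u))\ge\frac12$. Therefore
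$$
\mu_A\big(X(\varphi)\ge X(u)\big)\ge\tfrac14e^{-C\|\nabla^pu\|^2}.\tag{8}
$$

Take $\chi\in C_c^\infty((-1,1)^d)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]^d$. With $n=1+\lfloor\log_2s\rfloor$, define
$$
u_0(x+z)=\begin{cases}\chi(z/s),&d<2p,\\ n^{-1}\sum_{j=0}^{n-1}\chi(2^{-j}z),&d=2p,\\ \mathbf 1_{z=0},&d>2p.\end{cases}
$$
Then $u_0(x)=1$, $u_0$ vanishes on $\bar A$, and $\|\nabla^pu_0\|^2\le C\sigma(s)^{-2}$. For $d=2p$, the last bound follows from
$$|\nabla^pu_0(x+z)|\le Cn^{-1}(1+|z|)^{-p}\,\mathbf 1_{|z|\le s+p}.$$

Applying (8) to $tu_0$ gives the first claim, and applying it to $\sigma(s)u_0$ gives the last.

The function $t\mapsto\mu_A(\varphi_x\ge t)$ is log-concave. Comparing its logarithm with the tangent at $0$ shows that it is at most $\frac12e^{-2f_{A,x}(0)t}$. Taking $t=\sigma(s)$ and using the first claim bounds $f_{A,x}(0)$. ∎

## 4. The main estimate

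In Sections 4 and 5 we assume $3d>2p$.

**Proposition 8.** For every $\eta\in(0,\frac14]$ there is $K\ge b$, independent of $\varepsilon$ and $\Lambda$, with the following property. For every finite family $\mathcal S$ of distinct cubes of side at least $K\lambda$,
$$\mathbf P(\text{all cubes of }\mathcal S\text{ are bad})\le\eta^{|\mathcal S|}.$$
The cubes may have different sides and may be nested.

*Proof.* Denote the probability by $\pi(\mathcal S)$. A bad cube has a child contained in $\Lambda$, so only finitely many cubes can ever be bad. Hence
$$M=\max_{\mathcal S}\eta^{-|\mathcal S|}\pi(\mathcal S)$$
is finite and attained. The empty family gives the value $1$. Suppose that $M>1$, and take a maximizing family $\mathcal S\ne\emptyset$.

Let $Q$ be a largest cube of $\mathcal S$, let $s$ be its side, and let $Q^+\notin\mathcal S$ be its parent. For each child $Q'$ of $Q$, define the event
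$$
E_{Q'}=\{\text{all cubes of }\mathcal S\text{ are bad},\ Q^+\text{ is good},\ Q'\cap\bar A=\emptyset\}.
$$
Then
$$
\pi(\mathcal S)\le\pi(\mathcal S\cup\{Q^+\})+\sum_{Q'}\mathbf P(E_{Q'}).\tag{9}
$$

Consider the map $(A,x)\mapsto A\cup\{x\}$ on $E_{Q'}\times Q'$. It has three properties.

1. It is injective, because $x$ is the only point of $A\cup\{x\}$ in $Q'$.
2. Every cube of $\mathcal S\setminus\{Q\}$ is still bad for $A\cup\{x\}$. A cube not containing $x$ is unaffected. A cube containing $x$ lies inside $Q'$, since $Q$ is largest. It then contains exactly one point of $\bar A\cup\{x\}$, so it is bad.
3. We have $\mathbf P(A\cup\{x\})\ge c\varepsilon\sigma(s)^{-1}\mathbf P(A)$. This follows from (5), Lemma 6(iii), and Lemma 5 applied to the good cube $Q^+$.

Summing over $A\in E_{Q'}$ and over the $(s/b)^d$ choices of $x$ gives
$$c\,\varepsilon g(s)\,\mathbf P(E_{Q'})\le\pi(\mathcal S\setminus\{Q\}).$$
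By (1), $\varepsilon g(s)\ge\varepsilon_0K^{1/2}$. Choose $K$ so large that the sum in (9) is at most $\frac\eta2\pi(\mathcal S\setminus\{Q\})$. Dividing (9) by $\eta^{|\mathcal S|}$ then gives
$$M\le\eta M+\tfrac12M<M,$$
a contradiction. ∎

Now fix $\eta\le\frac14$ so small that $\theta=2b^d\sqrt\eta$ satisfies
$$
3^d\,4^{5^d}\,\theta^{1/(4\cdot5^d)}\le e^{-1}.\tag{10}
$$
Let $L$ be the smallest power of $b$ with $L\ge K\lambda$. Thus $L\asymp\lambda$.

Let $S_x$ be the smallest side, at least $L$, of a good cube containing $x$. A bad cube of side $s\ge bL$ has a child disjoint from $\bar A$. All $(s/(bL))^d$ cubes of side $L$ in that child are bad. Proposition 8 therefore gives
$$
\mathbf P(S_x>s)\le Ce^{-c(s/\lambda)^d}\qquad\text{for all }s>0.\tag{11}
$$
By Lemma 5 and (1), $G_A(x)\le C\sigma(S_x)^2\le Ch^2(S_x/\lambda)^{2p}$. Hence
$$
\mathbf E\,G_A(x)^2\le Ch^4.\tag{12}
$$
Moreover, Lemma 6(ii) gives
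$$\mu(\varphi_x\ge t)\le\mathbf P(S_x>s_t)+e^{-ct^2/\sigma(s_t)^2}\le Ce^{-cI(t)}.$$
This is the upper bound in Theorem 1(b).

## 5. Exponential decay: proof of Theorem 1(a)

Let $\ell$ be the smallest power of $b$ with $\ell\ge\max(bL,\xi)$. Then $\ell\asymp\xi$ and $L^d\sigma(L)^2\le C\ell^{2p}$. Call the cubes $B_i=\ell i+\{0,\dots,\ell-1\}^d$ *blocks*.

A block is **regular** if, in each of its children, at least half of the $n_0=(\ell/(bL))^d$ cubes of side $L$ are good. By Proposition 8 and a union bound, for any $n$ distinct blocks,
$$
\mathbf P(\text{all }n\text{ blocks are irregular})\le\big(b^d(2\sqrt\eta)^{n_0}\big)^n\le\theta^n.\tag{13}
$$

**Lemma 9.** If $B$ is a regular block and $u\in\mathbb R^\Lambda$, then
$$\|\nabla^ju\|_{B^*}^2\le C\ell^{2(p-j)}\mathcal E_{A,B}(u),\qquad0\le j\le p.$$

*Proof.* Take $P$ from Lemma 4 for the cube $B$. Fix a child of $B$, and let $S$ be the union of its good cubes $Q$ of side $L$. Then $|S|\ge c\ell^d$. The sets $Q^*$ lie in $B^*$ and have bounded overlap, so Lemma 5 gives
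$$\|u\|_S^2\le CL^d\sigma(L)^2\mathcal E_{A,B}(u)\le C\ell^{2p}\mathcal E_{A,B}(u).$$
By (3), the same bound holds for $\|P\|_S^2$. Hence every child of $B$ contains a point where $P^2\le C\ell^{2p-d}\mathcal E_{A,B}(u)$. Now (2) gives the claimed bound for $P$, and (3) gives it for $u-P$. ∎

**Construction of the weight.** Let $x\in B_{i_x}$ and $y\in B_{i_y}$. Call $i\in\mathbb Z^d$ *unsafe* if some block $B_{i'}$ with $|i-i'|\le2$ is irregular.

Consider paths in $\mathbb Z^d$ whose steps have sup norm one. A step costs $0$ if one of its endpoints is unsafe, and $1$ otherwise. Let $T(i)$ be the least cost of a path from $i_x$ to $i$. Then $T$ is $1$-Lipschitz. If $B_i$ is irregular, $T$ is constant on $\{i':|i'-i|\le2\}$.

Choose a nonnegative $\omega\in C_c^\infty((-1,1)^d)$ with $\sum_i\omega(\cdot-i)=1$. For $\kappa\in(0,1]$ put
$$\psi(z)=\kappa\sum_iT(i)\,\omega(z/\ell-i).$$
On the real cube $\ell(i+[-1,2]^d)$, only indices within distance $2$ of $i$ contribute. On that cube, therefore:

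* $|\psi-\kappa T(i)|\le2\kappa$;
* the derivatives of $\psi$ of order $1\le j\le p$ are bounded by $C\kappa\ell^{-j}$;
* $\psi$ is constant if $B_i$ is irregular.

We can write $R_{\pm\psi}u(z)=D(Fu)(z)$ with $F=e^{\pm(\psi(z)-\psi(\cdot))}-1$. Since $\ell\ge r+p$, this vanishes when $z$ lies in an irregular block. For every $z$, the Leibniz rule gives
$$|R_{\pm\psi}u(z)|\le C\kappa\sum_{j=0}^p\ell^{j-p}\sum_{|z'-z|\le r}|\nabla^ju(z')|.$$
Square this, sum over the regular blocks, and apply Lemma 9:
$$\|R_{\pm\psi}u\|^2\le C\kappa^2\sum_B\mathcal E_{A,B}(u)\le C\kappa^2\mathcal E_A(u).$$
Fix a constant $\kappa$ small enough for Lemma 6(i) to apply. Then, for every $A$,
$$
|\mu_A(\varphi_x\varphi_y)|\le Ce^{-\kappa T(i_y)}\sqrt{G_A(x)G_A(y)}.\tag{14}
$$

**Linear growth of $T$.** Let $n=|i_x-i_y|\ge1$, and suppose that $T(i_y)\le n/2$. Consider the first $n$ steps of a self-avoiding optimal path. At least $n/2$ of them cost nothing, so they visit at least $n/4$ unsafe indices.

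At most $2\cdot5^dn$ indices lie within distance $2$ of this part of the path. At least $n/(4\cdot5^d)$ of them belong to irregular blocks. There are at most $3^{dn}$ choices for the $n$ steps, and at most $4^{5^dn}$ choices for the set of irregular indices. By (13) and (10),
$$\mathbf P\big(T(i_y)\le n/2\big)\le e^{-n}.$$
Consequently $\mathbf Ee^{-2\kappa T(i_y)}\le2e^{-\kappa n}$, and this also holds for $n=0$.

Average (14) over $A$, and use Cauchy–Schwarz and (12):
$$|\mu(\varphi_x\varphi_y)|\le Ch^2e^{-\kappa n/2}.$$
Since $n\ge|x-y|/\ell-1$ and $\ell\asymp\xi$, this proves Theorem 1(a). ∎

## 6. The matching bounds

### An upper bound on the density

In this subsection $d$ and $p$ are arbitrary, and we allow site-dependent strengths $\varepsilon_x\in[0,\varepsilon]$. Put
$$
\gamma(x)=\mathbf E\Big[\frac{\mathbf 1_{x\notin A}}{\sigma(\operatorname{dist}(x,\bar A))}\Big]\le1,
\qquad\Theta(R)=\sum_{0<|z|<R}\frac1{\sigma(|z|)}.
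$$
By (5) and Lemma 7,
$$
\mathbf P(x\in A)=\varepsilon_x\,\mathbf E[\mathbf 1_{x\notin A}\,q_A(x)]\le C_1\varepsilon_x\gamma(x).\tag{15}
$$

Let $R\ge1$ satisfy $C_1\varepsilon\Theta(R)\le\frac12$, and suppose $\operatorname{dist}(x,\Lambda^c)>R$. Either $\operatorname{dist}(x,\bar A)\ge R$, or a nearest point of $\bar A$ belongs to $A$ and lies at distance less than $R$. Hence
$$
\gamma(x)\le\frac1{\sigma(R)}+\sum_{0<|z|<R}\frac{\mathbf P(x+z\in A)}{\sigma(|z|)}
\le\frac1{\sigma(R)}+\frac12\max_{|z|<R}\gamma(x+z).
$$
Iterating gives
$$
\gamma(x)\le\frac2{\sigma(R)}+2^{-n}\qquad\text{whenever }\operatorname{dist}(x,\Lambda^c)>nR.\tag{16}
$$

**Proof of Theorem 2.** If $3d<2p$, then $p-d/2>d$, so $\Theta(\infty)<\infty$. For $\varepsilon\le1/(2C_1\Theta(\infty))$, the bound (16) holds for every $R$. Thus $\gamma(x)\to0$ as $\operatorname{dist}(x,\Lambda^c)\to\infty$. By (15) and Lemma 7,
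$$\mu(|\varphi_x|\le t)\le C_1(\varepsilon+2t)\gamma(x)\to0.\qquad∎$$

### Completion of the proof of Theorem 1

Assume again that $3d>2p$. By (1),
$$\Theta(R)\le C\sum_{1\le j<R}\frac{g(j)}j\le Cg(R).$$
Also $\Theta(1)=0$. So $R=\max(1,c_1\lambda)$ satisfies $C_1\varepsilon\Theta(R)\le\frac12$ if the constant $c_1\le1$ is small enough. For this choice $\sigma(R)\ge ch$. Taking $n=\lceil\log_2h\rceil$ in (16) yields
$$
\mathbf P(x\in A)\le C\varepsilon_x/h\qquad\text{whenever }\operatorname{dist}(x,\Lambda^c)>N.\tag{17}
$$

**Parts (b) and (c).** Let $Y\subset\Lambda$ be at distance more than $N$ from $\Lambda^c$. Let $Z(\tau)$ and $\mathbf E_\tau$ refer to the model with strength $\tau\varepsilon$ on $Y$ and $\varepsilon$ elsewhere. By (17), for $0<\tau\le1$,
$$\frac{d}{d\tau}\log Z(\tau)=\frac{\mathbf E_\tau|A\cap Y|}{\tau}\le C|Y|\lambda^{-d}.$$
For the original model we obtain
$$\mathbf P(A\cap Y=\emptyset)=\frac{Z(0)}{Z(1)}\ge e^{-C|Y|\lambda^{-d}}.$$

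Take $Y=\{z:|z-x|<s_t\}$ and apply Lemma 7 on the event $A\cap Y=\emptyset$. Since $I(t)\ge1$, this gives $\mu(\varphi_x\ge t)\ge e^{-CI(t)}$. The case $t=h$, together with (a), gives $\mu(\varphi_x^2)\asymp h^2$. This completes (b).

For (c), take $Y=\{z:|z-x|<\lambda\}$, use the last claim of Lemma 7, and recall that $\xi=\lambda$.

**Part (d).** The upper bound on the density is (17). For the lower bound, the cube of side $L$ containing $x$ is good with probability at least $\frac34$. Lemmas 5 and 6(iii) and the identity in (15) then give
$$\mathbf P(x\in A)\ge\frac{c\varepsilon}h\Big(\frac34-\mathbf P(x\in A)\Big).$$
Since $\varepsilon/h=\varepsilon_0\lambda^{-d}\le\varepsilon_0$, it follows that $\mathbf P(x\in A)\ge c\lambda^{-d}$.

For the free energy, let $\mathbf E^t$ and $h(t)$ refer to pinning strength $t$. Then
$$\frac1{|\Lambda|}\log\frac{Z^\varepsilon_\Lambda}{Z^0_\Lambda}=\int_0^\varepsilon\frac{\mathbf E^t|A|}{t|\Lambda|}\,dt.$$
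The integrand is at most $C_1$ by (15), and it is at least $c/h(t)$. Its upper limit along cubes is at most $C/h(t)$ by (17).

The function $h(t)$ is nonincreasing, and $h(\varepsilon/2)\le Ch(\varepsilon)$ by (1). Hence $\int_0^\varepsilon dt/h(t)\asymp\varepsilon/h\asymp\lambda^{-d}$. The reverse Fatou lemma completes the proof. ∎

## 7. The Gaussian membrane: proof of Theorem 3

Here $\mu_A$ is Gaussian. A local linear functional $X$ has variance
$$v_X(\bar A)=\sup\{X(u)^2:\ u=0\text{ on }\bar A,\ \|\Delta u\|\le1\},$$
which is decreasing in $\bar A$.

**The limit.** We use monotonicity, as in [BV, Sch]. The quantity $q_A(x)=(2\pi v_{\varphi_x}(\bar A))^{-1/2}$ is increasing in $A$. By (5), $\mathbf P$ therefore satisfies the FKG lattice condition.

Let $\Lambda\subset\Lambda_1$. The law of $\bar A$ in volume $\Lambda$ is its law in volume $\Lambda_1$ conditioned on the increasing event $\Lambda_1\setminus\Lambda\subset A$. By the FKG inequality,
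$$\mu(e^{iX})=\mathbf E\,e^{-v_X(\bar A)/2}$$
decreases as $\Lambda$ grows. It thus has the same limit along every exhausting sequence.

Theorem 1(a) gives tightness, so the measures converge. The limit is translation invariant because it does not depend on the sequence. Covariances converge as well, by the uniform tail bound in Theorem 1(b).

**Dimensions two and three.** Parts (a) and (c) of Theorem 1 give
$$|\Gamma(x)|\le Ch^2e^{-c|x|/\xi},\qquad\sum_x|\Gamma(x)|\asymp h^2\xi^d.$$
If $c_2$ is a small constant and $\xi$ is large, the sites with $|x|\le c_2\xi$ contribute at most half of this sum. Hence $\sum_x|x|^2|\Gamma(x)|\asymp h^2\xi^{d+2}$.

**Dimension four.** Schweiger [Sch, Theorem 1.5] proved that, for small $\varepsilon$,
$$\Gamma(0)\ge\frac{|\log\varepsilon|}{32\pi^2}-C\log|\log\varepsilon|.$$
We prove the matching upper bound.

Let $B$ be the block containing $0$, and let $\bar u$ be the mean of $u$ on $B$. The Fourier multiplier of the functional $u(0)-\bar u$ is bounded in modulus by $\min\{C\ell|k|,\,1+C/(\ell|k|)\}$. The inverse symbol of $\Delta^2$ is $|k|_2^{-4}+O(|k|^{-2})$, and the unit sphere in $\mathbb R^4$ has area $2\pi^2$. Cauchy–Schwarz therefore gives
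$$|u(0)-\bar u|^2\le\Big(\frac{\log\ell}{8\pi^2}+C\Big)\|\Delta u\|^2.$$

If $B$ is regular and $u$ vanishes on $\bar A$, Lemma 9 gives $|\bar u|\le\ell^{-2}\|u\|_B\le C\|\Delta u\|$. Thus, when $B$ is regular,
$$\mu_A(\varphi_0^2)\le\frac{\log\ell}{8\pi^2}+C\sqrt{\log\ell}.$$

In this dimension $n_0\asymp h^2$, so (13) shows that $B$ is irregular with probability at most $Ce^{-ch^2}$. By (12) and Cauchy–Schwarz, this event contributes $O(1)$ to the variance. Finally, $\log\ell\sim\frac14|\log\varepsilon|$. ∎
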